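\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[round]{natbib}

\newcommand{\pc}{p_{c}}
\newcommand{\pz}{p_{0}}
\newcommand{\pw}{{\bar{p}}}
\newcommand{\EQ}[1]{Equation~\ref{eq:#1}}
\newcommand{\TAB}[1]{Table~\ref{tab:#1}}

\begin{document}
\title{The zero of the Euler characteristic as a rigorous bound on percolation thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The zero $\pz$ of the mean Euler characteristic is known from simulations to lie just above the site percolation threshold $\pc$ of many planar lattices. We prove $\pc\le\pz$ for all periodic quadrangulations, also when their faces are decorated at random with probability at most $1/2$, and for the Archimedean lattices of coordination number three. For the square lattice this gives $\pc\le(\sqrt5-1)/2<0.618034$, where the previous bound was $0.666894$. For the honeycomb lattice we obtain $\pc<0.7384$. The proofs need no computer.
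\end{abstract}

Let the vertices of a planar lattice $\Lambda$ be colored independently, black with probability $p$ and white with probability $\pw=1-p$. The number of black clusters minus the number of their holes, averaged and taken per site, is the mean Euler characteristic (MEC) $\chi(p)$. It equals the matching polynomial of \citet{Sykes_64}. \citet{Neher_08} tabulated its nontrivial zero $\pz$ for the Archimedean lattices, their duals and many other tilings, and found from numerical thresholds that $\pz$ is a close upper bound for the site threshold $\pc$. They explained this ordering by a scaling ansatz, which also led them to an estimator $p^*$. The confidence intervals of \citet{Riordan_07}, which rely on random sampling, support the ordering for the Archimedean lattices.

Proven bounds have been too weak to confirm it even for the square lattice, where $\pz\approx0.6180$ and $\pc\approx0.5927$. There, the substitution method gave $\pc\le0.679492$ \citep{Wierman_95} and later $\pc\le0.666894$ \citep{Wierman_24}, while $\pc>0.556$ is due to \citet{Berg_96}. For the honeycomb lattice, the best upper bound known to us is $0.7434$ \citep{May_07}, again above $\pz\approx0.7413$.

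Our main result is that
\begin{equation}
\label{eq:main}
\pc(\Lambda)\le\pz=\frac{\sqrt5-1}{2}
\end{equation}
\emph{for every lattice $\Lambda$ whose faces are quadrilaterals.} By a lattice we mean a connected, locally finite, doubly periodic plane graph in which each face is bounded by a cycle. No further symmetry is assumed. We first derive an inequality for crossing probabilities of finite plane graphs, then convert it into a threshold bound, and finally go through the lattices class by class.

\section*{A combinatorial inequality for crossing probabilities}

We need a family of graphs that is preserved when boundary edges are contracted. A \emph{board} is a finite connected plane graph $G$, with loops and multiple edges allowed, such that
\begin{itemize}
\item[(i)] the outer face is bounded by a cycle of four vertices $\ell,t,r,b$ (left, top, right, bottom), called the terminals;
\item[(ii)] every inner face incident with $r$ or $b$ has degree at most three.
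\end{itemize}
The degree of a face is the length of its boundary walk. The vertices other than the terminals are called sites, and only sites are colored. Let $H(G)$ be the probability that $\ell$ and $r$ are joined by a path whose interior vertices are all black sites. Let $V(G)$ be the same probability for $t$ and $b$. Note that both refer to \emph{black} paths.

For $n\ge3$, define $\pi_n\in(0,1)$ by
\begin{equation}
\label{eq:pin}
\pi_n^{\lfloor (n-1)/2\rfloor}+\pi_n^{\lceil (n-1)/2\rceil}=1 .
\end{equation}
Thus $\pi_3=1/2$, $\pi_4=(\sqrt5-1)/2$ and $\pi_5=1/\sqrt2$. We shall show that \emph{every board whose inner faces have degree at most $n$ satisfies}
\begin{equation}
\label{eq:crossing}
H(G)+V(G)\ge1\qquad\text{for }p\ge\pi_n .
\end{equation}
The proof is by induction on the number of edges, so we assume \EQ{crossing} for all such boards with fewer edges than $G$.

Suppose first that $G$ has a loop or a cut vertex. Let $G'$ be the block (maximal 2-connected loopless subgraph) containing the outer cycle. Each inner face of $G'$ is bounded by a cycle, and each piece of $G$ inside this cycle is attached to it at one vertex only. The whole cycle therefore lies on the boundary of a single face of $G$ inside it. Hence $G'$ is a smaller board with face degrees at most $n$. Its crossings are crossings of $G$, and \EQ{crossing} follows.

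We may now assume that all faces of $G$ are bounded by cycles. Let $F$ be the inner face next to the outer edge $\ell t$, and list its vertices in order as
\begin{equation}
\ell=v_0,\;v_1,\;\ldots,\;v_k,\;v_{k+1}=t,\qquad 0\le k\le n-2 .
\end{equation}
If $r$ or $b$ occurs in this list, then $F$ is a triangle by (ii). In that case $\ell$ is adjacent to $r$, or $t$ is adjacent to $b$, so that $H(G)=1$ or $V(G)=1$. This case also starts the induction.

Otherwise $v_1,\ldots,v_k$ are distinct sites. For $0\le j\le k$, we form $G_j$ by deleting the outer edge $\ell t$, contracting the path $v_0\ldots v_j$ into $\ell$, and contracting the path $v_{j+1}\ldots v_{k+1}$ into $t$. The edge $v_jv_{j+1}$ becomes the new outer edge $\ell t$. No inner face gains in degree or becomes newly incident with $r$ or $b$. Thus $G_j$ is a smaller board, and with $h_j=H(G_j)$ we have
\begin{equation}
\label{eq:hypothesis}
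V(G_j)\ge1-h_j .
\end{equation}
In terms of $G$, the number $h_j$ is the probability that one of $v_0,\ldots,v_j$ is joined to $r$ through black sites not on $F$. Consequently
\begin{equation}
\label{eq:monotone}
h_0\le h_1\le\ldots\le h_k .
\end{equation}

Next we read the colors on $F$ from either end. Let $J$ be the largest $j\le k$ for which $v_1,\ldots,v_j$ are all black, and let $J'$ be the smallest $j\ge0$ for which $v_{j+1},\ldots,v_k$ are all black. For $1\le j\le k$,
\begin{equation}
\label{eq:exit}
\Pr(J\ge j)=p^{j},\qquad \Pr(J'\ge j)=1-p^{k+1-j}.
\end{equation}
A left--right crossing of $G_J$ extends along $F$ to a left--right crossing of $G$. Likewise, a top--bottom crossing of $G_{J'}$ extends to one of $G$. Since $J$ and $J'$ are independent of the sites not on $F$, it follows that
\begin{equation}
H(G)\ge\langle h_J\rangle,\qquad V(G)\ge\langle V(G_{J'})\rangle\ge1-\langle h_{J'}\rangle ,
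\end{equation}
where the last step is \EQ{hypothesis}. We add these inequalities and sum by parts using \EQ{exit}, with the result
\begin{equation}
\label{eq:master}
H(G)+V(G)-1\;\ge\;\sum_{j=1}^{k}\left(p^{j}+p^{k+1-j}-1\right)\left(h_j-h_{j-1}\right).
\end{equation}
The second factor in each term is nonnegative by \EQ{monotone}. The first is at least $p^j+p^{n-1-j}-1$, which is convex in $j$ and symmetric about $(n-1)/2$. By \EQ{pin} it is therefore nonnegative for $p\ge\pi_n$. This completes the proof of \EQ{crossing}.

The constant $\pi_n$ in \EQ{crossing} cannot be lowered. Take a path $\ell,v_1,\ldots,v_{n-2},t$ inside the outer cycle, put $j=\lfloor(n-1)/2\rfloor$, and join $b$ to $v_1,\ldots,v_j$ and $r$ to $v_j,\ldots,v_{n-2}$. This board has $H=p^j$ and $V=p^{n-1-j}$.

For $n=3$, \EQ{crossing} reflects the familiar fact that the game of Hex has no draw. The induction is a form of the standard exploration of a percolation interface. The variable $J$ marks the edge through which the interface leaves $F$ under the connectivity of the lattice. The variable $J'$ does the same for the matching connectivity with the colors exchanged. As in the substitution method \citep{Wierman_90}, two models are compared by a local stochastic ordering. Here, however, only the exit edge has to be ordered, and the two models are the lattice and its own matching partner.

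\section*{From crossing probabilities to thresholds}

We use the sharpness of the percolation transition \citep{Menshikov_86,Aizenman_87} in the form given by \citet{Antunovic_08}: for site percolation with $p<\pc$ on a connected, locally finite, quasi-transitive graph, the probability that the cluster of a given vertex has at least $m$ vertices decays exponentially in $m$.

Let us say that a model on a doubly periodic graph \emph{has long paths} if there is a $c>0$ such that, for all large $m$, some fixed set of $O(m^2)$ vertices contains a black path of diameter at least $cm$ with probability at least $c$. Sharpness and a union bound give
\begin{equation}
\label{eq:criterion}
\text{long paths at density }p\quad\Longrightarrow\quad\pc\le p .
\end{equation}

We shall also need a version for periodic, site-dependent probabilities $0<p_v<1$: if there are long paths at $(p_v)$, then every periodic choice with $p'_v>p_v$ for all $v$ percolates. To see this, pick a small $\varepsilon>0$ and periodic integers $k_v$ with $p_v\le1-(1-\varepsilon)^{k_v}<p'_v$. Replace each $v$ by a clique of $k_v$ copies, adjacent to all copies of its neighbors. The new graph has long paths at the uniform density $\varepsilon$, so it percolates at every $\varepsilon'>\varepsilon$. For $\varepsilon'$ close to $\varepsilon$, the probability that $v$ has a black copy is still below $p'_v$, which proves the assertion.

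Now let $\Lambda$ be a lattice whose faces have at most $n$ sides. Take two infinite paths running along the two periods of $\Lambda$. For large $m$, two translates of each cut out a region with $O(m^2)$ vertices. Its boundary is a cycle made of four arcs, with opposite arcs at distance at least $m$. We place one terminal outside each arc and join it to all vertices of that arc, endpoints included. We then join the terminals in a cycle. All new inner faces are triangles, so the result is a board. By \EQ{crossing}, one of its two crossings has probability at least $1/2$ at $p=\pi_n$. \EQ{criterion} now yields
\begin{equation}
\label{eq:general}
\pc(\Lambda)\le\pi_n
\end{equation}
\emph{for every lattice whose faces have at most $n$ sides.}

\section*{Bounds for two-dimensional lattices}

\subsection*{Quadrangulations -- site percolation}

If all faces of $\Lambda$ are $n$-gons, Euler's formula gives $n/(n-2)$ edges and $2/(n-2)$ faces per site. Counting black vertices, edges and faces, we can write the MEC as
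\begin{equation}
\label{eq:mec}
\chi(p)=p-\frac{n\,p^2}{n-2}+\frac{2\,p^n}{n-2}
=-\frac{p\,\pw}{n-2}\sum_{j=1}^{n-2}\left(p^{j}+p^{n-1-j}-1\right).
\end{equation}
The terms of this sum are the coefficients in \EQ{master} for $k=n-2$. Thus $p\ge\pz$ says that $J$ is at least as large as $J'$ on average, whereas $p\ge\pi_n$ says that it is stochastically at least as large.

For $n=4$ the two coefficients are equal, and the two conditions coincide. Indeed $\chi(p)=p\,\pw\,(1-p-p^2)$, so that $\pz=\pi_4$, and \EQ{general} becomes \EQ{main}. This covers the square lattice, the dice lattice and the dual of $(3,4,6,4)$. For the square lattice, the same number has long been known as an uncontrolled small-cell renormalization estimate \citep{Reynolds_80}.

\subsection*{Randomly decorated quadrangulations -- site percolation}

\citet{Neher_08} also considered mosaics in which each face is independently \emph{decorated} with probability $s$, meaning that all its vertices are made adjacent. They observed $\pc(s)\le\pz(s)$ where the threshold exceeds $1/2$. Decorating a quadrilateral lowers the Euler characteristic by one if its black corners are exactly an opposite pair, and leaves it unchanged otherwise. For a quadrangulation, therefore,
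\begin{equation}
\chi(p,s)=p\,\pw\left(1-p-p^2-2sp\,\pw\right).
\end{equation}
The zero $\pz(s)$ decreases continuously from $\pi_4$ at $s=0$ to $1/2$ at $s=1/2$. We fix $0\le s\le1/2$ and $p=\pz(s)$, and record that
\begin{equation}
\label{eq:zero}
\pw-sp\,\pw=p^2+sp\,\pw,\qquad
\pw-s=\frac{(2p-1)(1-p\,\pw)}{2p\,\pw}\ge0 .
\end{equation}

We claim that $H+V\ge1$ at this $p$ for every board with face degrees at most four, when each inner face is decorated with probability $s$. In the induction, faces keep their decoration under contraction. A face of the block $G'$ takes the decoration of the corresponding face of $G$. Decoration has no effect on faces of degree at most three. Since $p\ge1/2$, the earlier proof therefore applies unless $F$ is a quadrilateral $\ell,v_1,v_2,t$.

In that case we use two more boards besides $G_0,G_1,G_2$. To form $G_\ell$, draw the diagonal $\ell v_2$ in $F$, delete the outer edge $\ell t$, and contract the diagonal into $\ell$. The vertex $v_1$ remains a site. The board $G_t$ is formed in the same way from the diagonal $tv_1$. Both have fewer edges than $G$ and face degrees at most four. Let $h^+$ and $h^-$ be the left--right crossing probabilities of $G_t$ given that $v_2$ is black or white, respectively. Then
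\begin{equation}
H(G_t)=p\,h^++\pw\,h^-,\qquad H(G_0)=h^-\le h^+ .
\end{equation}
The states of $F$ fall into five disjoint classes. In each class, a crossing of the appropriate smaller board gives a crossing of $G$:
\begin{center}
\begin{tabular}{|l|l|l||c|c|}
\hline
$v_1$ & $v_2$ & $F$ decorated & probability & crossing probability at least\\ \hline\hline
any & black & yes & $sp$ & $H(G_\ell)$\\
black & black & no & $(1-s)p^2$ & $H(G_2)$\\
black & white & any & $p\,\pw$ & $H(G_1)$\\
white & black & no & $(1-s)p\,\pw$ & $h^+$\\
white & white & any & $\pw^{\,2}$ & $h^-$\\ \hline
\end{tabular}
\end{center}
By the first relation in \EQ{zero}, the last two rows contribute
\begin{equation}
(1-s)p\,\pw\,h^++\pw^{\,2}h^-=sp\,H(G_t)+(1-s)p^2H(G_0)+p(\pw-s)(h^+-h^-).
\end{equation}
By the second, the final term is nonnegative. Hence
\begin{equation}
\label{eq:mixture}
\begin{split}
H(G)\ge{}&(1-s)p^2\left[H(G_0)+H(G_2)\right]+p\,\pw\,H(G_1)\\
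&+sp\left[H(G_\ell)+H(G_t)\right].
\end{split}
\end{equation}
Exchanging $\ell$ with $t$ and $r$ with $b$ swaps $G_0$ with $G_2$ and $G_\ell$ with $G_t$. So \EQ{mixture} also holds with $V$ in place of $H$. Its five weights add up to $p+p^2+2sp\,\pw=1$. Adding the two inequalities and using the induction hypothesis proves the claim.

A decoration is equivalent to an additional site at the center of the face, black with probability $s$. Given $0<s\le1/2$ and $p>\pz(s)$, choose $0<s'<s$ with $\pz(s')<p$. The boards cut from $\Lambda$ show that the centered lattice has long paths at $(\pz(s'),s')$. It therefore percolates at $(p,s)$. Together with \EQ{main}, this gives
\begin{equation}
\label{eq:decorated}
\pc(s)\le\pz(s),\qquad 0\le s\le\tfrac12 ,
\end{equation}
\emph{for every randomly decorated periodic quadrangulation.}

\subsection*{Honeycomb lattice -- site percolation}

For the honeycomb lattice, $\pi_6\approx0.7549$ exceeds $\pz$, and we argue differently. We give the two sublattices different densities and compare numbers of pivotal sites along a curve, in the manner of \citet{Aizenman_91}.

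Let $A$ be the vertex set of an $m\times m$ rhombus of the triangular lattice. Let $B$ consist of the centers of those upward triangles that have at least two corners in $A$. Joining each center to its corners in $A$ produces a piece of the honeycomb lattice. We attach terminals $\ell$ and $r$ to the $A$-sites on the left and right sides. Let $H(\alpha,\beta)$ be the probability of a black crossing when $A$-sites are black with probability $\alpha$ and $B$-sites with probability $\beta$. At $\beta=1$ we recover the triangular lattice, so $H(\frac12,1)=\frac12$ by the Hex property and symmetry.

Call a black site \emph{pivotal} if a crossing exists and every crossing uses that site. If $N_A$ and $N_B$ count the pivotal sites of either kind, the formula of \citet{Russo_81} reads
\begin{equation}
\alpha\,\partial_\alpha H=\langle N_A\rangle,\qquad \beta\,\partial_\beta H=\langle N_B\rangle .
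\end{equation}
Let $M$ be the number of edges with two pivotal endpoints. All pivotal sites lie on a shortest crossing, which has no chords. Each pivotal $A$-site thus meets at most two such edges, and $M\le2N_A$.

For a bound in the other direction, consider a pivotal site $y\in B$. After removal of $y$, its black neighbors connected to $\ell$ and those connected to $r$ form disjoint nonempty sets. As $y$ has at most three neighbors, one of these sets is a single site, and that site is pivotal. If $y$ has only two black neighbors, both are pivotal. Hence $y$ has two pivotal neighbors, except possibly when it has three black neighbors, in which case it has at least one.

Now fix all colors other than those of the neighbors of $y$. Suppose that the all-black coloring of the neighbors, of weight $\alpha^3$, makes $y$ pivotal with only one pivotal neighbor. Turning either of the other two neighbors white preserves a crossing and keeps $y$ pivotal. This produces two colorings, each of weight $\alpha^2(1-\alpha)$, in which $y$ has two pivotal neighbors. Given that $y$ is pivotal, its mean number of pivotal neighbors is therefore always at least
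\begin{equation}
\frac{\alpha^3+4\alpha^2(1-\alpha)}{\alpha^3+2\alpha^2(1-\alpha)}=\frac{4-3\alpha}{2-\alpha}.
\end{equation}
Summing over $y$ and using $M\le2N_A$, we find
\begin{equation}
\label{eq:differential}
\alpha\,\partial_\alpha H\ge\frac{4-3\alpha}{4-2\alpha}\;\beta\,\partial_\beta H .
\end{equation}

The curve $\alpha^2\beta^2(2-\alpha)=3/8$ passes through $(\frac12,1)$ and has slope $d\ln\beta/d\ln\alpha=-(4-3\alpha)/(4-2\alpha)$. By \EQ{differential}, $H$ does not decrease along it as $\alpha$ grows. Thus $H\ge1/2$, for every $m$, at the point where the curve meets $\alpha=\beta$. From \EQ{criterion} we conclude that $\pc$ is at most the root in $(0,1)$ of $p^4(2-p)=3/8$, so that
\begin{equation}
\label{eq:honeycomb}
\pc(6^3)<0.7384<\pz .
\end{equation}

\subsection*{Truncated lattices -- site percolation}

The lattices $(4,8^2)$ and $(4,6,12)$ arise from a 4-regular lattice $\Gamma$, the square and the kagom\'e lattice respectively, when each vertex is replaced by a 4-cycle. We call these 4-cycles cells. Every site has one neighbor outside its cell, its \emph{partner}. If all cells are decorated and sites are black with probability $u$, the model is equivalent to bond percolation on $\Gamma$ at density $u^2$. The bond threshold of $\Gamma$ is $1/2$ in the first case \citep{Kesten_80} and at most $0.5335$ in the second \citep{Wierman_90}. We choose $u^2$ above these values and substitute the cells one at a time, following the idea of the latter paper.

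Keep the cells at graph distance $1,\ldots,m$ from a fixed vertex $o$ of $\Gamma$, and add all missing partners of their sites. Attach $\ell$ to the four added sites belonging to $o$, and $r$ to the other added sites. In the decorated model, the probability of a black crossing from $\ell$ to $r$ is bounded below uniformly in $m$. In each step we remove the decoration of one kept cell $Q$ and raise the density of its sites from $u$ to $p$. By \EQ{criterion}, we have $\pc\le p$ provided that no step lowers the crossing probability.

Fix the colors outside $Q$. The step can matter only if no crossing avoids $Q$. Let $i$ and $j$ then be the numbers of black partners of $Q$ that are joined outside $Q$ to $\ell$ and to $r$. We may assume $i,j\ge1$. With $\bar u=1-u$, the crossing probability before the step is $(1-\bar u^{i})(1-\bar u^{j})$. Afterwards it is at least the probability of a connection along the 4-cycle. Taking the least favorable positions of the partners, the gain is at least $g_{ij}=g_{ji}$, where
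\begin{equation}
\begin{aligned}
g_{11}&=p^2(1-\pw^{\,2})-u^2, & g_{12}&=p^2(1+p\,\pw)-u(1-\bar u^2),\\
g_{13}&=p^2(1+\pw)-u(1-\bar u^3),\quad & g_{22}&=2p^2-p^4-(1-\bar u^2)^2 .
\end{aligned}
\end{equation}
For the parameters in \TAB{gains}, only $g_{22}$ is negative.

We compensate this loss by averaging over the colors of the four partners, with all other outside colors fixed. The type $(2,2)$ requires all four partners to be black. Of the two joined to $\ell$, one can be reached without passing through the other. Turning that other one white gives type $(1,2)$. The same operation on the side of $r$ gives type $(2,1)$, and both together give type $(1,1)$. Each recoloring multiplies the weight by at least $\rho=\pw/p$. The mean gain is therefore nonnegative whenever
\begin{equation}
g=g_{22}+2\rho\,g_{12}+\rho^2g_{11}\ge0 .
\end{equation}
\TAB{gains} shows that this holds, and so
\begin{equation}
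\pc(4,8^2)\le0.755,\qquad \pc(4,6,12)\le0.776 .
\end{equation}
Both values are below $\pz$. These two lattices have also been treated by computer-assisted substitution, and we do not claim that our two values are the best available.

\begin{table}[ht]
\centering
\small
\begin{tabular}{|l||r|r||r|r|r|r||r|}
\hline
lattice & $u$ & $p$ & $g_{11}$ & $g_{12}$ & $g_{13}$ & $g_{22}$ & $g$\\ \hline\hline
$4,8,8$ & $0.7072$ & $0.755$ & $0.0356$ & $0.0288$ & $0.0202$ & $-0.0208$ & $0.0015$\\ \hline
$4,6,12$ & $0.7305$ & $0.776$ & $0.0383$ & $0.0294$ & $0.0208$ & $-0.0183$ & $0.0018$\\ \hline
\end{tabular}
\caption{\label{tab:gains}Truncated lattices -- site percolation. The values of $u$ and $p$ are exact, and the other entries are lower bounds.}
\end{table}

\section*{Summary and discussion}

\TAB{summary} collects the bounds. For the square lattice, the distance from the proven upper bound to the numerical threshold drops from $0.074$ to $0.025$. Triangulations are covered by \EQ{general} with $n=3$, and the exact thresholds of the kagom\'e and $(3,12^2)$ lattices \citep[see][]{Suding_99} lie below their $\pz$. The ordering $\pc\le\pz$ is thus established for seven of the eleven Archimedean lattices and for eight of their eleven duals.

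\begin{table}[ht]
\centering
\begin{tabular}{|l||r|r||r|}
\hline
lattice & bound proved here & $\pz$ & $\pc$ (numerical)\\ \hline\hline
$4,6,12$ & $0.776$ & $0.7833$ & $0.7478$\\ \hline
$4,8,8$ & $0.755$ & $0.7689$ & $0.7297$\\ \hline
$6,6,6$ & $0.7384$ & $0.7413$ & $0.6970$\\ \hline
$4,4,4,4$ & $(\sqrt5-1)/2$ & $0.6180$ & $0.5927$\\ \hline
dual($3,6,3,6$) & $(\sqrt5-1)/2$ & $0.6180$ & $0.5848$\\ \hline
dual($3,4,6,4$) & $(\sqrt5-1)/2$ & $0.6180$ & $0.5824$\\ \hline
\end{tabular}
\caption{\label{tab:summary}Upper bounds on site percolation thresholds. The last two columns are quoted, to four decimals, from the supplement of \citet{Neher_08}.}
\end{table}

We have not proved the ordering for $(3,4,6,4)$, $(3^4,6)$, $(3^2,4,3,4)$ and $(3^3,4^2)$. For the three pentagonal duals, \EQ{general} gives $1/\sqrt2$, which is above $\pz\approx0.6914$. \EQ{crossing} applies to pieces of the rhombic Penrose tiling, but our passage to the threshold uses periodicity. We also make no statement about the estimator $p^*$. Finally, since $\pi_4$ is optimal for boards, a bound below $\pz$ for the square lattice will have to use more than the face degrees of a finite region.

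\end{document}
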